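\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Sph{\mathbf{S}}
\def\DD{\mathcal{D}}
\def\MM{\mathcal{M}}
\def\CC{\mathcal{C}}
\def\PP{\mathcal{P}}
\def\TT{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Isomonodromic deformations of spherical surfaces]
{Ergodicity of isomonodromic deformations of spherical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conic points of a spherical metric with integer angles can be moved without changing its monodromy. These motions foliate the moduli space of metrics with prescribed angles. In every genus $g\ge2$, and for all integer angles satisfying the non-bubbling condition, it is shown that this foliation is ergodic on each connected component, and that every leaf with generic monodromy is dense in its component.
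\end{abstract}
\maketitle

\section{Introduction}

A {\sl spherical surface} is a closed oriented surface $S$ with a Riemannian metric of curvature $1$ having conic points $b_1,\ldots,b_n$ of angles $2\pi\theta_1,\ldots,2\pi\theta_n$. Throughout the paper, the genus $g$ of $S$ is at least $2$, and the $\theta_j$ are positive integers. The area of such a surface is
\begin{equation}\label{area}
2\pi\Big(2-2g+\sum_j(\theta_j-1)\Big).
\end{equation}
The metric is induced by a branched {\sl developing map} $f$ from the universal cover $\tilde S$ to the unit sphere $\Sph\subset\R^3$. This map is equivariant under the {\sl monodromy} $\rho:\pi_1(S)\to SO(3)$. Surfaces with given $\theta=(\theta_1,\ldots,\theta_n)$, up to isometries preserving orientation and labels, form the {\sl moduli space} $\MM_g(\theta)$.

There are two traditional approaches to the classification of spherical metrics. One of them fixes the conformal structure and the conic points; see the survey \cite{E} and the finiteness theorem in \cite{Tan}. The other fixes the monodromy and looks for the remaining invariants. For example, Gabrielov \cite{G} describes a generic spherical quadrilateral by the four great circles containing the images of its sides and a combinatorial invariant, its net. This method originated in the study of integer angles in genus $0$ \cite{EG}.

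In higher genus, $\MM_g(\theta)$ is non-empty whenever (\ref{area}) is positive \cite{MP}, and the possible monodromies were determined by Le Fils \cite{LF}. The monodromy does not determine the metric even locally, because each conic point can be moved while $\rho$ is kept fixed. These motions define the {\sl isomonodromic foliation} of $\MM_g(\theta)$, with leaves of complex dimension $n$ and real codimension $6g-6$. Thus the second approach requires us to know which surfaces can be deformed into each other along a leaf.

We call $\theta$ {\sl odd} if $\sum(\theta_j-1)$ is odd. For integer angles this is exactly the non-bubbling condition of Mondello and Panov \cite{MP}. Our main result (Theorem \ref{main}) is the following.

\smallskip
{\sl For every $g\ge2$ and every odd $\theta$, the isomonodromic foliation is ergodic on each connected component of $\MM_g(\theta)$. Every leaf whose monodromy lies outside a countable union of proper algebraic subsets is dense in its component.}
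\smallskip

So the leaves have no measurable invariants, and a generic surface can be brought arbitrarily close to any other surface of its component just by moving its conic points. There is no restriction on the number of these points. For $\theta=(2g)$, a generic leaf is a Riemann surface dense in a space of real dimension $6g-4$.

The closest earlier results concern abelian differentials, where one fixes the periods and moves the zeros. Ergodicity on the principal stratum is due to McMullen \cite{McM} for $g=2,3$, and to Calsamiglia, Deroin and Francaviglia \cite{CDF2} and Hamenst\"adt \cite{Ham} in general. For other strata see \cite{W,CW}. Motion of branch points of projective and hyperbolic structures is studied in \cite{CDF1,Bil,Lin}. The method of \cite{CDF2} is to prove that the differentials with given periods form a connected set, and then to transfer the dynamics of the modular group to the foliation. In our setting the modular group acts ergodically on the monodromies by Goldman's theorem \cite{Go2}, but we do not know whether the surfaces with given monodromy and angles form a connected set. We work inside a single leaf instead.

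The proof is organized as follows. Section \ref{section:leaves} contains basic facts and estimates. In Section \ref{section:degeneration} we move one conic point to the nearest obstacle. Either it collides with another conic point, or the surface acquires a {\sl neck}, an annulus which can be rotated without changing the monodromy (Proposition \ref{degeneration}). In Section \ref{section:necks} we show that the necks occurring in one leaf fill $S$ (Theorem \ref{fill}). Otherwise the leaf would give a holomorphic disk in Teichm\"uller space with bounded image in the curve graph, and we exclude this using an idea of Shiga \cite{Sh}. Section \ref{section:twists} contains an auxiliary statement on twist flows. In Section \ref{section:ergodicity}, rotation of necks takes the place of the Dehn twists in the ergodicity argument of Goldman and Xia \cite{GX}.

The case when $\sum(\theta_j-1)$ is even is not settled here; see Remark \ref{even}.

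\section{Spherical surfaces and their leaves}\label{section:leaves}

From now on $\theta$ is odd, and $\Theta=\sum\theta_j$. We allow $\theta_j=1$, since such conic points appear in an induction. A {\sl simple curve} is an isotopy class of essential simple closed curves on $S$. A family of simple curves {\sl fills} $S$ if every simple curve has positive intersection number with one of its members. In that case a finite subfamily also fills $S$.

\subsection{Local coordinates}
Let $\DD=\DD(\theta)$ be the space of developing maps with labeled conic points, up to isotopy of $S$. The isotopies may move the conic points. The space $\MM_g(\theta)$ is the quotient of $\DD$ by rotations of $\Sph$ and by changes of marking.

Choose lifts $\tilde b_j$ of the conic points, and put $v_j=f(\tilde b_j)$. By the Ehresmann--Thurston principle for branched structures (see \cite{CDF1,Bil}), the data $(\rho,v_1,\ldots,v_n)$ are local coordinates on $\DD$. A {\sl leaf} of $\DD$ is a connected component of a fiber of $\rho$. Its image is a leaf of $\MM_g(\theta)$.

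The coordinate $v_j$ is changed by the following {\sl surgery}. Suppose that a ball centered at $b_j$ is a {\sl standard cone}, that is, a $\theta_j$-fold cover of a round disk $D\subset\Sph$ branched over its center. Replace this ball by the $\theta_j$-fold cover of $D$ totally branched over another point $v\in D$. In a stereographic coordinate the new cover is $\zeta\mapsto v+\zeta^{\theta_j}$, so we obtain a holomorphic family of Riemann surfaces and developing maps.

\subsection{The space of monodromies}\label{sub:monodromy}
The Euler number of the bundle $f^*T\Sph$ on $S$ equals the area divided by $2\pi$. As this number is odd, $\rho$ does not lift to $SU(2)$. Thus lifts of the images of standard generators of $\pi_1(S)$ satisfy
\begin{equation}\label{relation}
[A_1,B_1]\cdots[A_g,B_g]=-I.
\end{equation}
Let $N$ and $M$ be the spaces of conjugacy classes of solutions of (\ref{relation}) in $SU(2)$ and in $SL(2,\C)$, respectively. A local choice of lifts defines a submersion from $\DD$ to $N$, which we also denote by $\rho$. Changing the lifts changes only the signs of traces. We use three known facts.

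\smallskip
\noindent{\bf(M1)} $M$ is a smooth irreducible affine variety of dimension $6g-6$. The subset $N$ is a compact maximal totally real submanifold, fixed pointwise by the complex conjugation $\sigma$. We have $H^1(M,\Q)=0$, and the restriction $H^2(M,\Q)\to H^2(N,\Q)$ is injective. Indeed, $N$ is simply connected, and it is the minimum set of a proper Morse--Bott function on $M$ whose other critical manifolds have index at least $2g$ \cite{Hit}.

\noindent{\bf(M2)} The points defining faithful representations $\pi_1(S)\to PSL(2,\C)$ are dense in $M$ \cite{DK}.

\noindent{\bf(M3)} For a simple curve $\gamma$, the Hamiltonian field $X_\gamma$ of $\tr\rho(\gamma)$ is an algebraic vector field on $M$, tangent to $N$. Where $\tr\rho(\gamma)\ne\pm2$, its complex orbit is obtained by cutting the flat bundle along $\gamma$ and regluing it by $\mathrm{diag}(z,z^{-1})$, $z\in\C^*$, in an eigenbasis of $\rho(\gamma)$. The orbits in $N$ correspond to $|z|=1$. On $N$, the Hamiltonian flows of the functions $\arccos(\tr\rho(\gamma)/2)$ for disjoint curves commute and have a common period \cite{Go1,JW}.

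\begin{df}
A monodromy $\rho$ is {\sl non-degenerate} if $\rho(\gamma)\ne1$ in $SO(3)$ for every simple curve $\gamma$, and if the image of the fundamental group of every essential pair of pants has no fixed point on $\Sph$.
\end{df}

\begin{lemma}\label{codim}
The degenerate monodromies form a countable union of semialgebraic subsets of $N$ of codimension at least $2$.
\end{lemma}

\begin{proof}
The equation $\prod_{i\le h}[A_i,B_i]=-I$ in $SU(2)$ defines a set of dimension $6h-3$. With $I$ on the right, the dimension is at most $6h-2$. Hence the condition $\rho(\gamma)=\pm I$ has codimension $3$ for a non-separating curve, and at least $2$ for a separating one.

Consider a pair of pants with non-central boundary monodromies, whose eigenvalues are $e^{\pm i\phi_j}$, $0<\phi_j<\pi$, $j=1,2,3$. The $\phi_j$ satisfy the four spherical triangle inequalities, and a common fixed point exists exactly when one of these, say $h\ge0$, is an equality. The zeros of $h$ are its critical points. By (M3), they form a union of components of the fixed set of a Hamiltonian circle action. Such components have even codimension. By (M1) and (M2), none of them is open.
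\end{proof}

\subsection{Neighborhoods of the conic points}
The {\sl type} of a compact subsurface of $S$, not necessarily connected, is the set of non-trivial free homotopy classes of closed curves contained in it. A type is {\sl proper} if it is neither empty nor the type of $S$. Filling in complementary disks, and discarding disks and superfluous annuli, we obtain a subsurface $W$ determined by the type up to isotopy. The boundary curves of $W$ are the {\sl boundary curves of the type}. Each of them is isotopic to a boundary curve of every subsurface of this type. There is a number $k=k(g)$ such that a strictly increasing sequence of types has at most $k$ terms.

For $x\in\DD$, let $d$ be the distance on $S$ to the set of conic points, and let $U_s=\{d<s\}$. For almost every $s$ this is the interior of a compact subsurface with piecewise smooth boundary. We call these values {\sl regular}. Let $\CC_s(x)$ be the set of non-trivial classes of closed curves in $U_s$. It is a type for every $s>0$, and it increases with $s$. Polar coordinates at the conic points give
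\begin{equation}\label{polar}
\mathrm{length}(\partial U_s)\le2\pi\Theta s,\qquad
\mathrm{area}(U_s)\le\pi\Theta s^2 .
\end{equation}
We write $\Ext$ for extremal length on the closed Riemann surface underlying $x$.

\begin{lemma}\label{short}
If $a<b$ and $\CC_a(x)=\CC_b(x)$ is a proper type, then each of its boundary curves $\gamma$ satisfies $\Ext(\gamma)\le2\pi\Theta/\log(b/a)$.
\end{lemma}

\begin{proof}
Multiply the spherical length element by a function $\lambda\ge0$, and let $L$ be the infimum of the new lengths of curves in the class $\gamma$. For regular $s\in(a,b)$, the set $\partial U_s$ contains such a curve. By (\ref{polar}) and the Cauchy--Schwarz inequality, $L^2\le2\pi\Theta s\int_{\partial U_s}\lambda^2$. Dividing by $s$ and integrating, we get $L^2\log(b/a)\le2\pi\Theta\int_S\lambda^2$.
\end{proof}

The next lemma is a simple case of the absence of bubbling, cf.\ \cite{MP}.

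\begin{lemma}\label{nobubbling}
There is $\varepsilon=\varepsilon(\Theta)\in(0,1)$ such that $\CC_s(x)$ is empty or proper for all $x\in\DD$ and $s\le\varepsilon$.
\end{lemma}

\begin{proof}
Suppose that $s$ is regular and $\CC_s(x)$ is the type of $S$. Then the complement of some component of $U_s$ is a union of disks. If the boundary of such a disk has small length $l$, it develops to a closed curve of length $l$. So the area of the disk differs from a multiple of $4\pi$ by $O(l^2)$. By (\ref{polar}), the area of $x$ differs from a multiple of $4\pi$ by $O(\Theta^2s^2)$. This is impossible for small $s$, since the area is an odd multiple of $2\pi$.
\end{proof}

\section{Degeneration of surfaces in a leaf}\label{section:degeneration}

\subsection{Slices and rays}
Keeping $\rho,v_2,\ldots,v_n$ locally constant defines a foliation of $\DD$ by Riemann surfaces. The universal cover $\Lambda$ of one of its leaves is called a {\sl slice}. We do not distinguish between a point of $\Lambda$ and the corresponding surface. The coordinate $v=v_1$ is a local biholomorphism $\Lambda\to\Sph$, and we measure lengths in $\Lambda$ by the pulled-back spherical metric. The conformal structure defines a holomorphic map $\Phi$ from $\Lambda$ to the Teichm\"uller space $\TT$ of the closed surface $S$.

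We use Royden's form of the Schwarz lemma \cite{Roy}: for a holomorphic map from the unit disk to $\TT$, the images of $0$ and $z$ are related by a quasiconformal map of dilatation at most $(1+|z|)/(1-|z|)$.

\begin{lemma}\label{persist}
If $x,x'\in\Lambda$ are joined by a path of length $l$, then $\CC_s(x)\subset\CC_{s+l}(x')$ for all $s>0$.
\end{lemma}

\begin{proof}
Subdividing the path, we may assume that $x'$ is obtained from $x$ by a surgery in a ball $B$ of radius $2l$, and that $l$ is much smaller than $s$ and the distances between the conic points. Identify the two surfaces by a homeomorphism which is the identity outside $B$. Let $d$ and $d'$ be their distance functions.

In the closed ball $B$ we have $d'\le3l<s$. From a point outside $B$, follow a shortest path to the conic points of $x$. If it avoids $B$, then $d'\le d$ at that point. Otherwise it reaches $\partial B$, where $d=2l$ and $d'\le3l$, and so $d'\le d+l$ at that point. Thus $\{d<s\}\subset\{d'<s+l\}$.
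\end{proof}

\begin{lemma}\label{notsphere}
A slice is not a sphere.
\end{lemma}

\begin{proof}
Otherwise $\Phi$ is constant, and we have a holomorphic family of developing maps $f_x$, $x\in\Lambda$, on one hyperbolic plane. The points $\tilde b_j$ depend holomorphically on $x$, so they are constant. If $z$ is not a conic point, then $f'_x(z)$ is a nowhere vanishing section of the pull-back of $T\Sph$ by $x\mapsto f_x(z)$. Hence this map has degree $0$ and is constant. By continuity $v(x)=f_x(\tilde b_1)$ is constant, a contradiction.
\end{proof}

\begin{df}\label{ray}
For $x\in\Lambda$, let $r(x)\le\pi$ be the radius of the largest open disk centered at $v(x)$ on which $v$ has an inverse branch through $x$. By Lemma \ref{notsphere}, this branch does not extend across some boundary point $v_*$ of the disk. Lift a radius ending at $v_*$, and let $x_t$, $0<t\le r(x)$, be the point of the lift with $\dist(v(x_t),v_*)=t$. The path $(x_t)$ is a {\sl ray} from $x$. Note that $r(x_t)=t$.
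\end{df}

\begin{lemma}\label{raytype}
For every ray there are $t_0>0$ and a type $\CC$, empty or proper, such that
\begin{equation}\label{stable}
\CC_s(x_t)=\CC\quad\text{for}\quad 0<t<s\le t_0 .
\end{equation}
Moreover, $\CC\subset\CC_s(x)$ for every $s>r(x)$.
\end{lemma}

\begin{proof}
By Lemma \ref{persist}, the types $\CC_{2u}(x_u)$ decrease along the sequence $u=2^{-j}$. So they are all equal to some $\CC$ once $u\le t_0=2^{-j_0}$. For $t<s\le t_0$ and sufficiently small $u$ in this sequence, the same lemma gives
$$\CC_{2u}(x_u)\subset\CC_s(x_t)\subset\CC_{2t_0}(x_{t_0}),\qquad
\CC_{2u}(x_u)\subset\CC_{r(x)+u}(x).$$
It remains to apply Lemma \ref{nobubbling}.
\end{proof}

We call $\CC$ the {\sl type of the ray}. It describes the part of $S$ that collapses along the ray. A priori this part could be a complicated subsurface. The next lemma shows that such a collapse would be faster than the Schwarz lemma allows.

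\begin{lemma}\label{annuli}
If $\rho$ is non-degenerate, then the subsurface $W$ determined by the type of a ray is a union of annuli.
\end{lemma}

\begin{proof}
Suppose that a component $W_0$ of $W$ is not an annulus, and let $H\subset\pi_1(S)$ be its fundamental group. Let $t$ be small. The constants $C$ below do not depend on $t$.

On the surface $x_t$, choose a regular $s\in(2t,3t)$. By (\ref{stable}), a component $U$ of $\overline{U_s}$ becomes isotopic to $W_0$ when its complementary disks are filled in. The same is true of the component $U'$ of $U_{4t}$ containing $U$. So they have connected lifts $\tilde U\subset\tilde U'$ to $\tilde S$, both with stabilizer $H$.

Each component $V$ of $\tilde S\setminus\tilde U$ is bounded by one component $\beta$ of $\partial\tilde U$, which covers a curve of length at most $Ct$. If $\beta$ is compact, let $w_\beta$ be any point of $f(\beta)$. Otherwise the stabilizer of $\beta$ is generated by a conjugate of a boundary curve of $W_0$. Its monodromy is a non-trivial rotation, whose angle belongs to a finite set independent of $t$. This rotation moves the points of $f(\beta)$ by at most $Ct$, so $f(\beta)$ lies within $Ct$ of one of its fixed points, which we take as $w_\beta$. We make these choices $H$-equivariantly.

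Define $F_t:\tilde S\to\R^3$ by $F_t=f$ on $\tilde U$, and by
$$F_t=w_\beta+\max\big(0,\,1-\dist(\cdot,\tilde U)/t\big)\,(f-w_\beta)
\quad\text{on } V.$$
This map is $H$-equivariant and $C$-Lipschitz, and $|F_t|=1+O(t)$. Its derivative vanishes outside $\tilde U'$. By (\ref{polar}), its Dirichlet energy on $\tilde S/H$ is at most $Ct^2$.

Apply the Schwarz lemma in the disk of radius $t_0$ centered at $x_{t_0}$. It gives a quasiconformal map from $x_{t_0}$ to $x_t$, compatible with the markings, of dilatation at most $C/t$. Composing its lift with $F_t$, we obtain $H$-equivariant maps on the universal cover of the fixed surface $x_{t_0}$, whose energy modulo $H$ is at most $Ct$. By the Poincar\'e inequality, a subsequence converges in $L^2_{\rm loc}$ to a constant unit vector as $t\to0$. This vector is fixed by $\rho(H)$. Since $W_0$ contains an essential pair of pants, $\rho$ is degenerate, a contradiction.
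\end{proof}

\subsection{Clusters and necks}

\begin{df}\label{neck}
Let $A$ be a closed disk or an essential closed annulus embedded in a spherical surface, with no conic points on $\partial A$. Let $\tilde A$ be a connected lift of $A$. We say that $A$ is {\sl round} if there is a point $w\in\Sph$ with the following properties. It is fixed by the monodromy of the stabilizer of $\tilde A$. The function $\dist(f,w)$ has a constant value in $(0,\pi)$ on each component of $\partial\tilde A$, and decreases there in the inward direction.

A {\sl cluster} is a round disk containing at least two conic points. A {\sl neck} is a round annulus whose core curve has non-trivial monodromy.
\end{df}

\begin{prop}\label{degeneration}
Let $\rho$ be non-degenerate, and let $(x_t)$ be a ray of type $\CC$. If $\CC$ is empty, then $x_t$ contains a cluster for all small $t$. If $\CC$ is proper, then for all small $t$ the surface $x_t$ contains a neck whose core is a boundary curve of $\CC$.
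\end{prop}

\begin{proof}
Let $K$ be a large constant, chosen below. The number of components of $U_s$ on $x_t$ is at most $n$ and does not increase with $s$. Hence there is a regular $s\in(2t,3K^nt)$ such that each component $U'$ of $U_{Ks}$ contains exactly one component $U$ of $U_s$. Then $U$ and $U'$ contain the same conic points. For small $t$ we have $Ks<\min(t_0,1)$.

If $\CC$ is empty, choose $U$ containing $b_1$. If $\CC$ is proper, choose $U$ containing an essential curve. By Lemma \ref{annuli}, connected lifts $\tilde U\subset\tilde U'$ have a common stabilizer. It is trivial in the first case, and is generated by a boundary curve $\gamma$ of $\CC$ in the second.

Any two points of $U$ are joined in $U$ by a path shorter than $2ns$. It follows that $f(\tilde U)$ lies within $C_1s$ of a point $w$, where $C_1$ depends neither on $t$ nor on $K$. In the first case $w=f(\tilde b_1)$. In the second case $w$ is a fixed point of $\rho(\gamma)$, found from an essential boundary curve of $U$ as in the proof of Lemma \ref{annuli}.

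The function $h=\dist(f,w)$ descends to $U'$. A shortest path from a point of $U'$ to the conic points ends in $U$, and develops to an arc of a great circle. Therefore $|h-d|\le C_1s$ on $U'$. Take $K>2C_1+2$. Then the set $\{h\le(C_1+2)s\}$ is compact in $U'$, contains $U$, and has no conic points on its boundary. Take its component containing $U$, and fill in the complementary disks. We obtain a round disk in the first case, and a neck with core $\gamma$ in the second.

It remains to show that, in the first case, $U$ contains a conic point other than $b_1$. Suppose it does not. A geodesic loop at $b_1$ of length at most $3t$ would lie in $U$ and be contractible. It would develop to a closed geodesic arc shorter than $2\pi$, which is impossible. So the ball of radius $3t/2$ about $b_1$ is a standard cone. The surgery in this ball gives $r(x_t)\ge3t/2$, contrary to $r(x_t)=t$.
\end{proof}

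\section{Necks of a leaf}\label{section:necks}

For a leaf $L$ of $\DD$, let $\PP(L)$ be the set of cores of all necks of all surfaces in $L$.

\begin{thm}\label{fill}
If the monodromy of a leaf $L$ is non-degenerate, then $\PP(L)$ fills $S$.
\end{thm}

We prove this after two lemmas.

\begin{lemma}\label{collapse}
If a surface in $L$ contains a cluster, then there is a leaf $L'$ with the same monodromy and fewer conic points such that $\PP(L')\subset\PP(L)$.
\end{lemma}

\begin{proof}
Let $A$ be a cluster of $x\in L$. Its boundary covers $m$ times a circle of radius $a$ about $w$. Replace $A$ by a standard cone of angle $2\pi m$ and radius $a$, and mark the apex $b$. The new surface $y$ has fewer conic points. It has the same monodromy, so its vector of angles is odd. Let $L'$ be its leaf.

Conversely, let $y'\in L'$, and suppose that the ball of radius $a'$ about $b$ in $y'$ is a standard cone. Let $T$ be a M\"obius transformation taking the disk of radius $a$ about $w$ to the developed image of this ball. Replace the ball by $A$, with the developing map $T\circ f$. The result has the same angles and monodromy as $x$.

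Along a path in $L'$ starting at $y$, we can choose $a'$, $T$ and the gluing continuously, starting with the choices that give $x$. So all these surfaces belong to $L$. If $y'$ has a neck and $a'$ is small, then the replacement does not affect the boundary of the neck. Hence its core belongs to $\PP(L)$.
\end{proof}

Recall that the {\sl curve graph} has the simple curves as vertices, disjoint curves being adjacent. For $Y\in\TT$, let $\Pi(Y)$ be the set of simple curves with $\Ext_Y\le C_0$. Here $C_0\ge2\pi\Theta/\log2$ is chosen so large that $\Pi(Y)$ is never empty. The inequality
\begin{equation}\label{minsky}
i(\alpha,\beta)^2\le\Ext_Y(\alpha)\Ext_Y(\beta)
\end{equation}
from \cite{Min} implies that the diameter of $\Pi(Y)\cup\Pi(Y')$ in the curve graph is bounded in terms of the Teichm\"uller distance between $Y$ and $Y'$.

\begin{lemma}\label{disk}
Let $\Phi$ be a holomorphic map from the unit disk to $\TT$ such that $\bigcup_z\Pi(\Phi(z))$ is bounded in the curve graph. Then $\Phi$ has a non-tangential limit in $\TT$ at almost every boundary point.
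\end{lemma}

\begin{proof}
The first step is due to Shiga \cite{Sh}. The Bers embedding \cite{Bers} realizes $\TT$ as a bounded domain whose closure parametrizes Kleinian groups isomorphic to $\pi_1(S)$. For each non-trivial element of $\pi_1(S)$, the function $\tr^2-4$ is holomorphic near this closure and has no zeros in $\TT$. By the theorems of Fatou and of F.\ and M.~Riesz, at almost every boundary point $\Phi$ has a non-tangential limit $G$ which is a group without parabolic elements.

Suppose that $G\notin\TT$, and let $Y_j\to G$ be values of $\Phi$ on the corresponding radius. They leave every compact subset of $\TT$. By Kerckhoff's formula \cite{Ker}, there are weighted simple curves $\mu_j$ with $\Ext_{Y_0}(\mu_j)=1$ and $\Ext_{Y_j}(\mu_j)\to0$. We may assume that they converge to a measured lamination $\mu\ne0$.

The hyperbolic length of $\mu_j$ on $Y_j$ tends to $0$. By Bers' inequality, so does its length in the corresponding quasi-Fuchsian manifold. By continuity of the length function \cite{Br}, no component of $\mu$ is realizable in the hyperbolic manifold of $G$. In the absence of parabolic elements, an unrealizable component is an ending lamination \cite{Bon}. So the support of $\mu$ is minimal and filling. In particular, every non-zero measured lamination $\lambda$ with $i(\mu,\lambda)=0$ has the same support as $\mu$.

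We finish with the argument of Kobayashi and Luo, see \cite{MM}. Fix a simple curve $c$. By assumption, there are sequences $\gamma_j^0,\ldots,\gamma_j^m=c$, with $m$ independent of $j$, such that $\gamma^0_j\in\Pi(Y_j)$ and consecutive curves are disjoint or equal. Normalize these curves to have extremal length $1$ on $Y_0$, and pass to limits $\lambda^0,\ldots,\lambda^m$ along a subsequence. Then $i(\mu,\lambda^0)=0$ by (\ref{minsky}), and $i(\lambda^p,\lambda^{p+1})=0$ for all $p$. Thus all the $\lambda^p$ have the support of $\mu$. But $\lambda^m$ is supported on $c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
We use induction on $n$, for all odd $\theta$ at once. By Lemma \ref{collapse}, we may assume that no surface in $L$ contains a cluster. For $n=1$ this is automatic. Let $\Lambda$ be a slice of $L$. By Proposition \ref{degeneration}, all its rays have proper type. So Lemma \ref{raytype} gives
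\begin{equation}\label{radius}
\CC_s(x)=\emptyset\quad\Longrightarrow\quad r(x)\ge s\qquad(x\in\Lambda).
\end{equation}
Suppose that a simple curve $c$ has zero intersection number with all curves of $\PP(L)$.

We claim that $\Pi\circ\Phi$ has bounded image. For $x\in\Lambda$, there is $s=5^{-j}\varepsilon$ with $1\le j\le k$ such that $\CC_s(x)=\CC_{5s}(x)$. Let $x'$ be joined to $x$ by a path of length at most $s$. If this type is proper, then Lemma \ref{persist} gives
$$\CC_s(x)\subset\CC_{2s}(x')\subset\CC_{4s}(x')\subset\CC_{5s}(x).$$
By Lemma \ref{short}, a boundary curve of the type belongs to both $\Pi(\Phi(x))$ and $\Pi(\Phi(x'))$. If the type is empty, then $r(x)\ge5s$ by (\ref{radius}), and the Schwarz lemma bounds the Teichm\"uller distance between $\Phi(x)$ and $\Phi(x')$.

In both cases, $\Pi\circ\Phi$ moves by a uniformly bounded amount along paths of length $5^{-k}\varepsilon$. So the same holds for paths of length at most $\pi$. A ray from $x$ has length at most $\pi$. By Proposition \ref{degeneration} and Lemma \ref{short}, it leads to a surface $x_t$ for which $\Pi(\Phi(x_t))$ contains a curve of $\PP(L)$. That curve is within distance $1$ of $c$. This proves the claim.

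The map $\Phi$ is not constant: by (\ref{stable}) and Lemma \ref{short}, the extremal length of some curve tends to $0$ along a ray. Since $\TT$ is a bounded domain, $\Lambda$ is conformally a disk. By Lemma \ref{disk}, $\Phi$ has a non-tangential limit in $\TT$ at some boundary point $\zeta$. Let $B$ be a compact neighborhood of this limit. On $B$, the extremal lengths of all simple curves are bounded below by a positive constant.

If $\CC_\eta(x)\ne\emptyset$ for some $\eta<\varepsilon$, then there are $a<b$ in $[\eta,\varepsilon]$ with $\CC_a(x)=\CC_b(x)$ and $\log(b/a)=k^{-1}\log(\varepsilon/\eta)$. By Lemma \ref{short}, this is impossible when $\Phi(x)\in B$ and $\eta$ is sufficiently small. For such $\eta$, (\ref{radius}) gives
\begin{equation}\label{thick}
\Phi(x)\in B\quad\Longrightarrow\quad r(x)\ge\eta .
\end{equation}

Now let $x$ tend to $\zeta$ radially, and let $x'=x_{\eta/2}$ be the point on a ray from $x$ with $r(x')=\eta/2$. Identify the disk of Definition \ref{ray} with the unit disk, $x$ being its center. Then $x'$ has modulus
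$$\frac{\tan\big((r(x)-\eta/2)/2\big)}{\tan\big(r(x)/2\big)}\le e^{-\eta/2}.$$
So the hyperbolic distance in $\Lambda$ between $x$ and $x'$ is bounded, and $x'$ tends to $\zeta$ non-tangentially. Hence $\Phi(x')\in B$ eventually, which contradicts (\ref{thick}).
\end{proof}

\section{Twist flows along a filling family}\label{section:twists}

In this section $\PP$ is a finite family of simple curves filling $S$. Let $Z_\PP\subset N$ be the real algebraic set on which the fields $X_\gamma$, $\gamma\in\PP$, and their iterated brackets fail to span the tangent space.

\begin{prop}\label{brackets}
The set $Z_\PP$ has codimension at least $2$ in $N$.
\end{prop}

Spanning statements for particular families of curves are used in \cite{GX,FM}. For non-orientable surfaces, a filling family may have a rational first integral \cite{Sa}. We begin with regular first integrals, adapting the argument of Charles and March\'e \cite{CM} to the relation (\ref{relation}). The choice of the curve $\delta$ below follows an idea of March\'e and Simon \cite{MS}.

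\begin{lemma}\label{constant}
A regular function on $M$ annihilated by all $X_\gamma$, $\gamma\in\PP$, is constant.
\end{lemma}

\begin{proof}
For a multicurve $m$ on $S$, let $\tr_m$ be the product of the traces of its components. This function on $M$ is defined up to sign. We claim that the functions $\tr_m$ form a basis of $\C[M]$. They span $\C[M]$, because $M$ is a closed subvariety of the character variety of the once-punctured surface, whose coordinate ring is spanned by multicurves \cite{PS}.

Let $m_1,\ldots,m_p$ be distinct multicurves. There is a simple curve $\delta$ for which the numbers $i(m_j,\delta)$ are distinct. Indeed, simple curves are dense among projective measured laminations, so otherwise two of the functions $i(m_j,\cdot)$ would agree on an open set. A high power of a suitable pseudo-Anosov map moves into this open set a finite family of curves whose intersection numbers determine a multicurve. Then two of the $m_j$ would coincide.

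By (M2), there is a faithful $\rho\in M$ with $\tr\rho(\delta)\ne\pm2$. Let $\eta$ be a simple curve with $q=i(\eta,\delta)>0$. On the orbit (M3) of $X_\delta$ through $\rho$, the trace of $\eta$ is a Laurent polynomial in $z$ of degree at most $q$. The coefficient of $z^q$ is $\tr(P_1\cdots P_q\,\rho(\eta))$. Here $P_j$ is the projection onto one eigenline of $\rho(\delta_j)$ along the other, and $\delta_1,\delta_2,\ldots$ are the conjugates of $\delta$ whose axes are consecutively crossed by the axis of $\eta$. This coefficient vanishes only if some $\rho(\delta_j)$ and $\rho(\delta_{j+1})$ have a common eigenline. That is impossible, since they generate a non-abelian free group. If $q=0$, the trace of $\eta$ is constant on the orbit, and it is non-zero because $\pi_1(S)$ has no torsion. So the restrictions of the functions $\tr_{m_j}$ to the orbit have distinct degrees. This proves the claim.

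The Dehn twist along $\gamma$ moves a generic point of $M$ along its $X_\gamma$-orbit. So a regular function annihilated by $X_\gamma$ is invariant under this twist. The twist permutes our basis up to sign. Hence each multicurve in the expansion of the function has a finite orbit under the twist, and is therefore disjoint from $\gamma$. Since $\PP$ fills $S$, only the empty multicurve can occur.
\end{proof}

\begin{proof}[Proof of Proposition \ref{brackets}]
Suppose the contrary. We first find a connected Nash (that is, analytic and semialgebraic) hypersurface $V$, locally closed in $N$, to which all $X_\gamma$, $\gamma\in\PP$, are tangent. The set $Z_\PP$ is invariant under the flows of these analytic fields. So if it has codimension $1$, we can take a smooth piece of it.

If $Z_\PP=N$, then near a point of maximal rank the fields and their brackets define a foliation of positive codimension. Let $V_0$ be a Nash hypersurface in a small Nash transversal. The union $H$ of the local leaves through $V_0$ is an analytic hypersurface of $N$. Among the connected Nash submanifolds contained in $H$ whose projection to $V_0$ is a submersion, choose $V$ of maximal dimension. If some $X_\gamma$ were not tangent to $V$, we could sweep a small piece of $V$ by short arcs of its orbits. By (M3), the result would be a Nash submanifold with the same properties and of larger dimension. So all the fields and their brackets are tangent to $V$, and $\dim V=\dim H$.

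The Zariski closure $D$ of $V$ in $M$ is an irreducible hypersurface, invariant under $\sigma$ and tangent to all $X_\gamma$, $\gamma\in\PP$. Since $\sigma$ is antiholomorphic, the class $[D]\in H^2(M,\Q)$ satisfies $\sigma^*[D]=-[D]$. Since $\sigma$ fixes $N$, the restriction of $[D]$ to $N$ vanishes. By (M1), $[D]=0$.

On a smooth projective compactification of $M$, the closure of $D$ is therefore homologous to a rational combination of the boundary divisors. The first Betti number of the compactification is zero by (M1), so a multiple of $D$ is a principal divisor on $M$. Let $P$ be a regular function with zero set $D$. Multiplying it by $\overline{P\circ\sigma}$, we may assume that $P$ is real on $N$.

Let $\gamma\in\PP$, and take $\rho\in N\setminus D$ with $\tr\rho(\gamma)\ne\pm2$. The complex orbit of $X_\gamma$ through $\rho$ does not meet $D$. On this orbit $P$ is a Laurent polynomial in $z$ without zeros in $\C^*$, hence a monomial. As it is real for $|z|=1$, it is constant. Such points $\rho$ are Zariski dense in $M$, so $X_\gamma P=0$. By Lemma \ref{constant}, $P$ is constant, a contradiction.
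\end{proof}

\section{Ergodicity and dense leaves}\label{section:ergodicity}

A subset of $\MM_g(\theta)$ is {\sl saturated} if it is a union of leaves, and {\sl null} if its preimage in $\DD$ has Lebesgue measure zero.

\begin{df}
A monodromy $\rho$ is {\sl generic} if it is non-degenerate, if $\rho(\gamma)$ has infinite order for every simple curve $\gamma$, and if $\rho\notin Z_\PP$ for every finite filling family $\PP$.
\end{df}

By Lemma \ref{codim} and Proposition \ref{brackets}, the non-generic monodromies lie in a countable union of proper algebraic subsets of $N$.

\begin{thm}\label{main}
Let $g\ge2$, and let $\theta_1,\ldots,\theta_n$ be positive integers such that $\sum(\theta_j-1)$ is odd. Let $\MM$ be a connected component of $\MM_g(\theta)$.\newline
{\rm(i)} Every saturated Borel subset of $\MM$ is null or has null complement.\newline
{\rm(ii)} Every leaf in $\MM$ with generic monodromy is dense in $\MM$.
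\end{thm}

\subsection{Rotation of a neck}
Let $E\subset\MM$ be a saturated Borel set. Near a point $x\in\DD$, the indicator function of the preimage of $E$ has the form $u(\rho)$, where $u$ is a function on an open subset of $N$. Covering a path in a leaf by finitely many coordinate neighborhoods, we see that the germ of $u$ is the same at all points of that leaf.

\begin{lemma}\label{rotation}
Let $L$ be a leaf with monodromy $\rho$, and let $\gamma\in\PP(L)$. There are a neighborhood $O$ of $\rho$ in $N$ and $\delta>0$ with the following property. Let $\rho'\in O$ be such that $\rho'(\gamma)$ has infinite order. Then $u$ is almost everywhere constant along the orbit of $X_\gamma$ through $\rho'$, for times in $(-\delta,\delta)$. If $E$ is closed and $u(\rho')=1$, then $u=1$ on this whole segment.
\end{lemma}

\begin{proof}
Take a surface in $L$ having a neck with core $\gamma$. The boundary circles of the neck are regular level curves of $\dist(f,w)$, and $w$ depends continuously on the monodromy. So the neck persists on nearby surfaces. Let $x$ be such a surface, with monodromy $\rho'$ and neck $A$.

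The two boundary circles of $A$ turn about $w$ through total angles $2\pi l$ and $2\pi l'$, where $l,l'>0$. With the boundary orientation, they turn in the same direction and represent $\gamma$ and $\gamma^{-1}$. Thus $\rho'(\gamma)$ is the rotation about $w$ by $2\pi l$, and also by $-2\pi l'$. So $l+l'$ is a positive integer. As $l$ is irrational, so is $l/l'$.

Cut $x$ along the two circles, and glue $A$ back after shifting them by angles $\tau$ and $\tau'$. We obtain a continuous family of surfaces $x(\tau,\tau')$ with three properties.
\begin{itemize}
\item The point of $\MM_g(\theta)$ defined by $x(\tau,\tau')$ is periodic, with periods $(2\pi l,0)$ and $(0,2\pi l')$.
\item The surfaces $x(\tau+\phi,\tau'+\phi)$, $\phi\in\R$, lie in one leaf. Indeed, we may leave the developing map unchanged outside the lifts of $A$, and compose it on each lift with the rotation by $\phi$ about the corresponding point $w$. This rotation commutes with the monodromy of the stabilizer of that lift, so the new map has the same monodromy.
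\item The monodromy of $x(\tau,0)$ runs along the orbit of $X_\gamma$, by (M3).
\end{itemize}
By the first two properties, the indicator function of $\{\tau:x(\tau,0)\in E\}$ has the incommensurable periods $2\pi l$ and $2\pi l'$. Hence it is constant almost everywhere. If this set is closed and contains $0$, it is the whole line. The third property now gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\DD_0$ be a connected component of $\DD$ projecting onto $\MM$.

(i) Let $E$ be a saturated Borel set, and let $x\in\DD_0$ have non-degenerate monodromy $\rho$. By Theorem \ref{fill}, the leaf $L$ of $x$ has a finite filling family $\PP\subset\PP(L)$. For $\gamma\in\PP$, the rotation $\rho'(\gamma)$ has infinite order for almost all $\rho'$. So Lemma \ref{rotation} and Fubini's theorem give $X_\gamma u=0$ near $\rho$, in the sense of distributions. The same then holds for all brackets of these fields. Hence $du=0$ on the complement of $Z_\PP$ in a small ball about $\rho$. By Proposition \ref{brackets}, this complement is connected and has full measure. Thus the indicator function of $E$ is almost everywhere constant near $x$.

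For $j=0,1$, let $G_j\subset\DD_0$ be the set of points near which this function equals $j$ almost everywhere. These two sets are open and disjoint. All points outside $G_0\cup G_1$ have degenerate monodromy. By Lemma \ref{codim}, they form a closed set contained in a countable union of submanifolds of codimension at least $2$. Such a set does not separate $\DD_0$. So one of the sets $G_j$ is empty, and the other has full measure.

(ii) Let $E$ be the closure in $\MM$ of the image of a leaf $L$ with generic monodromy $\rho$. This set is saturated. Choose a finite filling family $\PP\subset\PP(L)$. Since $\rho\notin Z_\PP$, Chow's theorem gives curves $\gamma_1,\ldots,\gamma_m\in\PP$ and a cube centered at $0$ whose image under
$$(t_1,\ldots,t_m)\mapsto
\exp(t_mX_{\gamma_m})\circ\cdots\circ\exp(t_1X_{\gamma_1})(\rho)$$
has non-empty interior. They can be chosen so that all the orbit segments involved lie in the range of Lemma \ref{rotation}.

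We show by induction on $j$ that $u=1$ on the image of the first $j$ flows. The trace of $\gamma_{j+1}$ on this image is an analytic function of $t_1,\ldots,t_j$. At the origin it is the trace of an element of infinite order, so the same is true on a dense set of parameters. Lemma \ref{rotation} applies at these parameters, and the induction step follows because $E$ is closed.

Thus $E$ has non-empty interior. By (i), its complement is null. Being open, the complement is empty. \qed

\begin{cor}
For odd $\theta$, a Borel function on $\MM_g(\theta)$ that does not change under isomonodromic deformations is almost everywhere constant on each connected component.
\end{cor}

\begin{rmk}\label{even}
Some condition on the monodromy is necessary in (ii): a leaf whose monodromy lies in a proper closed subgroup of $SO(3)$ is not dense. We do not know whether this is the only obstruction.

When $\sum(\theta_j-1)$ is even, the space of monodromies is singular and Lemma \ref{nobubbling} fails, since all the topology of $S$ can concentrate near one point. Then the bound on $\Pi\circ\Phi$ in the proof of Theorem \ref{fill} is lost. We expect Theorem \ref{main} to hold in that case as well, but we have not proved it.
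\end{rmk}

\end{document}
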